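\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\hgt}{ht}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Sets with no cube differences beyond the Weyl barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
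\begin{document}
\maketitle
\begin{abstract}
\noindent
We prove that a set $A\subseteq\{1,\ldots,N\}$ in which no two elements differ by a positive cube satisfies $|A|\ll N^{11/12-\delta}$ for an absolute $\delta>0$. This improves the exponent $59/60$ of Fan, Lott, Magyar, Matolcsi and Ruzsa, and it passes the limit $11/12$ set by Weyl's inequality.
\end{abstract}

\section{Introduction}
Let $D_k(N)$ be the largest size of a subset of $[N]=\{1,\ldots,N\}$ in which no two elements differ by a positive $k$th power. Furstenberg~\cite{Fur} and S\'ark\"ozy~\cite{Sar} showed that $D_k(N)=o(N)$. A long sequence of density increment arguments, including \cite{PSS,BM}, led to the bound
\[
D_2(N)\ll N\exp(-c\sqrt{\log N})
\]
of Green and Sawhney~\cite{GS}, and Adajar et al.~\cite{Adajar} obtained nearly as much for every $k$. Preprints of OpenAI~\cite{OAI} give $D_k(N)\ll_k N^{1-c_k}$ with extremely small $c_k>0$. For cubes, Fan, Lott, Magyar, Matolcsi and Ruzsa~\cite{FLMMR} built a nonnegative cosine polynomial with cube frequencies and small constant term, and deduced that
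\[
D_3(N)\ll_\eps N^{59/60+\eps}.
\]

Fourier methods meet a natural limit at the exponent $11/12$. On the minor arcs, Weyl's inequality saves a factor $N^{1/12}$ in an exponential sum over the cubes up to $N$. Together with Parseval's identity, this controls only sets of density above $N^{-1/12}$. Our main result passes this limit.

\begin{theorem}\label{thm:main}
Let $\delta=10^{-10}$. Then $D_3(N)\ll N^{11/12-\delta}$.
\end{theorem}

We have not tried to optimize $\delta$. Applying the theorem to Bohr sets gives the following corollary, in which $\|\cdot\|$ is the distance to the nearest integer.

\begin{corollary}\label{cor:bohr}
There is an absolute constant $C$ with the following property. Let $d\ge1$, $X\ge1$, $\alpha_1,\ldots,\alpha_d\in\R$ and $\eta_1,\ldots,\eta_d\in(0,1]$. If
\[
\eta_1\cdots\eta_d\ge CX^{-1/4-3\delta},
\]
then some integer $1\le n\le X$ satisfies $\|\alpha_in^3\|<\eta_i$ for every $i$.
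\end{corollary}

For $d=1$ this goes beyond Danicic's bound $\min_{n\le X}\|\alpha n^3\|\ll_\eps X^{-1/4+\eps}$ of 1957~\cite{Danicic}, which as far as we know is still the best in the literature. Any bound for $D_3(N)$ with exponent below $11/12$ must therefore improve on Danicic's. Maynard~\cite{Maynard} proved a statement of the same shape for general polynomials without constant term, with an unspecified small exponent.

The weights in our proof come from \cite{FLMMR}, which builds on Matolcsi and Ruzsa~\cite{MR}. The use of high moments to control Fourier coefficients at rationals follows \cite{BM,GS,OAI}, and square function estimates like Lemma~\ref{lem:moments} appear in \cite{IW,OAI}. On the minor arcs we study the points $w\theta$ on a long closed horocycle, as Marklof and Str\"ombergsson~\cite{MS} did. Hille~\cite{Hille} recently proved their equidistribution at the critical scale by using Hecke averages. Our averaging over prime multipliers is in the spirit of K\'atai~\cite{Katai} and of Bourgain, Sarnak and Ziegler~\cite{BSZ}. The power saving comes from Young's large sieve for rationals~\cite{Young}.

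In the other direction, Lewko~\cite{Lewko} used Ruzsa's construction~\cite{Ruzsa} to show that $D_3(N)\gg N^{0.8616}$. We do not settle the question, raised in \cite{FLMMR}, of whether $\log D_3(N)/\log N$ converges. Nor do we improve Weyl's inequality at every point of the minor arcs.

Throughout, $\e(t)=\exp(2\pi it)$, and $\E$ denotes the average over a finite set or over a period. Estimates involving $\eps$ hold for every $\eps>0$. Implied constants may depend on $\eps$ and on parameters described as fixed.

\section{Sketch of the proof}
Put $\sigma_0=1/12+\delta$ and $X=N^{1/3}$, and let $D(q)$ be the least $d\ge1$ with $q\mid d^3$. We may assume that $D_3(N)/N^{1-\sigma_0}$ is at least as large as at all smaller integers. An extremal set $A$ then has density at least $N^{-\sigma_0}$, and passing to a residue class modulo a small $q$ increases the density by a factor at most $2D(q)^{3\sigma_0}$. If $f$ is the normalized indicator function of $A$ and $T$ is any weighted exponential sum over positive cubes, then
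\[
N\int_0^1|\widehat f(\theta)|^2\,\Re T(\theta)\,d\theta=0.
\]
We take the weights of \cite{FLMMR}, truncated at $R=N^\delta$. The major arc at $0$ contributes $\gg1$, and the main term at $a/q$ is nonnegative when $D(q)\le R$. We must show that everything else contributes $o(1)$. There are two separate obstacles, and both occur exactly at $\sigma_0=1/12$.

The first is on the major arcs. When $D(q)\asymp Y$ is a little larger than $R$, the arithmetic factor can be as large as $Y^{-1/2}$. The $r$th moment method bounds the corresponding sum of $|\widehat f(a/q)|^2$ by $N^{\sigma_0/r}Y^{3\sigma_0}$. Exact orthogonality needs $Y^{3r}\le N$, and this gives only $Y^{6\sigma_0}$. We show that a sum of fractions with cube denominators is rarely small without being zero. This allows $Y^{3r}\ge N^{1.01}$.

The second is on the minor arcs. We show that a cubic Weyl sum is $O(X^{3/4-\kappa})$ there, for some $\kappa>0$, outside a set so small that the trivial bound $|\widehat f|\le1$ suffices on it. Differencing a large Weyl sum along multiples of primes gives a weight zero automorphic function $\Phi$ of mean zero, such that $\E_p\Phi(pz)$ is large at about $X$ points $z$ with real parts $6\theta w$. The large sieve shows that the whole horocycle contains only about $X$ well-separated points with this property. So the progressions attached to different exceptional $\theta$ overlap heavily, and this forces those $\theta$ to be almost rational multiples of one another.

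\section{The weighted exponential sum}

\subsection{Bounds for the arithmetic factors.}
The function $D$ is multiplicative, with $D(p^m)=p^{\lceil m/3\rceil}$. Define a second multiplicative function $\rho$ by
\[
\rho(p^{3u+1})=p^{u+1/2},\qquad \rho(p^{3u+2})=\rho(p^{3u+3})=p^{u+1}\qquad(u\ge0).
\]
Checking prime powers gives
\begin{equation}\label{eq:rho}
\rho(q)\ge\max\bigl(q^{1/3},\ D(q)^{1/2},\ (q^2D(q)^3)^{1/10}\bigr).
\end{equation}
The classical evaluation of complete sums \cite[Section 4.2]{Vaughan} gives $\E_n\,\e(an^3/p^m)\ll1/\rho(p^m)$ for $p\nmid a$.

Let $c_d(n)=\sum_{u\mid d}\mu(d/u)u\1_{u\mid n}$ be the Ramanujan sum. For $(a,q)=1$ put
\[
C_d(a,q)=\E_n\,c_d(n)\e(an^3/q).
\]
We quote the following facts.

\begin{lemma}[{\cite[Section 3]{FLMMR}}]\label{lem:weights}
The numbers $C_d(a,q)$ are real and vanish unless $d\mid D(q)$. There are numbers $0<\gamma_p\le p^{-1/3}$ with $\gamma_p\ll p^{-1/2}$, and a multiplicative function $b_d$ with $0<b_{p^j}\le\gamma_p^j$, such that
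\[
\sum_{d\mid D(q)}b_dC_d(a,q)\ge0\qquad\text{whenever }(a,q)=1.
\]
\end{lemma}

For $R\ge1$ set
\[
w_R(n)=\sum_{d\le R}b_dc_d(n),\qquad S_R(a,q)=\sum_{d\le R}b_dC_d(a,q).
\]
Then $S_R(0,1)=1$, and $S_R(a,q)\ge0$ if $D(q)\le R$. Fix an absolute constant $p_*$ such that $\gamma_p\le p^{-0.4995}$ for all $p>p_*$.

\begin{lemma}\label{lem:factor}
Let $(a,q)=1$. Write $q=q_0q_1$, where the prime factors of $q_0$ are at most $p_*$ and those of $q_1$ exceed $p_*$. Then
\[
S_R(a,q)\ll q^\eps R^2/\rho(q)
\qquad\text{and}\qquad
S_R(a,q)\ll q^\eps D(q_0)^{-1/3}D(q_1)^{-0.4995}.
\]
\end{lemma}
\begin{proof}
Let $d\mid D(q)$. By the Chinese remainder theorem, $C_d(a,q)$ is a product over $p^m\parallel q$ of factors $A_j-A_{j-1}$. Here $j=v_p(d)$, $A_{-1}=0$, and $A_j=\E_n\,\e(a_pp^{3j}n^3/p^m)$ for some $a_p$ coprime to $p$. With $K=\lceil m/3\rceil$, we have $A_K=1$ and $A_j\ll1/\rho(p^{m-3j})$ for $0\le j<K$. Hence
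\[
A_j-A_{j-1}\ll\min\bigl(p^j/\rho(p^m),\ p^{-(K-j)/2}\bigr)\qquad(0\le j\le K).
\]
The first bound gives $C_d(a,q)\ll q^\eps d/\rho(q)$, and summing over $d\le R$ proves the first assertion. The second bound gives
\[
\sum_{d\mid D(q)}b_d|C_d(a,q)|\ll q^\eps\prod_{p^K\parallel D(q)}\max(\gamma_p,p^{-1/2})^K,
\]
which proves the second.
\end{proof}

\subsection{Major and minor arcs.}
Let $X$ be large. As in \cite{FLMMR}, put $h(t)=6t^2X^{-3}(1-t^3/X^3)$ and
\[
T(\theta)=\sum_{1\le n\le X}h(n)w_R(n)\e(n^3\theta),\qquad
J(t)=\Bigl(\frac{\sin\pi t}{\pi t}\Bigr)^2.
\]
The major arcs are the intervals $|q\theta-a|\le X^{-5/3}$ with $q\le X^{4/3}$ and $(a,q)=1$. They are pairwise disjoint. Their complement in $\R/\Z$ is
\[
\fm=\{\theta:\ \|q\theta\|>X^{-5/3}\text{ for all }1\le q\le X^{4/3}\}.
\]
Define
\[
S^*(\theta)=\sup_{Y\le X}\,\sup_{\xi\in\R}\Bigl|\sum_{1\le n\le Y}\e(\theta n^3+\xi n)\Bigr|.
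\]
By Dirichlet's theorem, each $\theta\in\fm$ has an approximation $|\theta-a/q|\le q^{-2}$ with $(a,q)=1$ and $X^{4/3}<q\le X^{5/3}$. Weyl's inequality \cite[Lemma 2.4]{Vaughan} therefore gives
\begin{equation}\label{eq:weyl}
S^*(\theta)\ll X^{3/4+\eps}\qquad(\theta\in\fm).
\end{equation}

\begin{lemma}\label{lem:arcs}
For every $\theta$ we have $T(\theta)\ll R^2S^*(\theta)/X$. On the major arc at $a/q$,
\[
\Re T(a/q+\beta)=S_R(a,q)J(X^3\beta)+O(R^3X^{-1/3+\eps}).
\]
\end{lemma}
\begin{proof}
The weight $w_R$ is a sum of at most $R^2$ linear phases with coefficients at most one. The function $h$ vanishes at $X$ and has total variation $O(1/X)$ on $[0,X]$. Partial summation gives the first claim.

By \cite[Theorem 4.1]{Vaughan}, for $\theta=a/q+\beta$ with $(a,q)=1$,
\[
\sum_{1\le n\le Y}\e(\theta n^3)=\E_n\,\e(an^3/q)\int_0^Y\e(\beta t^3)\,dt+O\bigl(q^{1/2+\eps}(1+Y^3|\beta|)^{1/2}\bigr).
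\]
Apply this to $u^3\theta$ and $Y/u$, after reducing $au^3/q$. On a major arc, for $Y\le X$, we obtain
\[
\sum_{1\le n\le Y}u\1_{u\mid n}\,\e(\theta n^3)=\E_n\bigl(u\1_{u\mid n}\,\e(an^3/q)\bigr)\int_0^Y\e(\beta t^3)\,dt+O(uX^{2/3+\eps}).
\]
Multiply by $b_d\mu(d/u)$, sum over $u\mid d$ and $d\le R$, and insert $h$ by partial summation. The second claim follows, since $\Re\int_0^Xh(t)\e(\beta t^3)\,dt=J(X^3\beta)$.
\end{proof}

\section{Fourier coefficients at rational points}
In this section $M$ is a large integer, $\sigma=1/12+10^{-4}$, and $F:[M]\to\mathbb C$ satisfies
\begin{equation}\label{eq:spread}
\frac1M\sum_x|F(x)|\le1,\qquad |F|\le M^\sigma,\qquad
\frac qM\sum_{x\equiv b\,(q)}|F(x)|\le2D(q)^{3\sigma}
\end{equation}
for all $q\le M^{1/4}$ and all $b$. Sums over $x$ run over $[M]$. For a function $G$ on $[M]$, write $\widehat G(\xi)=M^{-1}\sum_xG(x)\e(-\xi x)$. Put
\[
E(q)=\sum_{\substack{a\bmod q\\(a,q)=1}}|\widehat F(a/q)|^2.
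\]

\begin{proposition}\label{prop:energy}
Let $Y\ge1$.
\begin{enumerate}
\item[\textnormal{(i)}] If $1\le Q\le M^{1/4}$, then
\[
\sum_{q\le Q,\ D(q)\le Y}E(q)\ll M^\eps(Q^2Y^3)^\sigma.
\]
\item[\textnormal{(ii)}] If $q_0\ge1$ and $D(q_0)Y\le M^{1/5000}$, then
\[
\sum_{(q,q_0)=1,\ Y\le D(q)<2Y}E(q_0q)\ll M^\eps D(q_0)^{0.251}Y^{0.499}.
\]
\end{enumerate}
\end{proposition}

In (ii) the exponent of $Y$ is below $1/2$, even though $6\sigma>1/2$.

\subsection{Moments over a full period.}
For $G$ on $[M]$, define the $q$-periodic function
\[
G_q(n)=\sum_{\substack{a\bmod q\\(a,q)=1}}\widehat G(a/q)\e(an/q)=\frac1M\sum_xG(x)c_q(n-x),
\]
and let $G^{m,b}(x)=m\1_{x\equiv b\,(m)}G(x)$. For periodic $g$, write $\|g\|_r=(\E_n|g(n)|^r)^{1/r}$. Given $1\le Q\le M^{1/4}$ and $Y\ge1$, set
\[
\cQ=\{q\le Q:D(q)\le Y\},\qquad \cQ_m=\{q:(q,m)=1,\ mq\in\cQ\}.
\]
The set $\cQ$ is closed under taking divisors. Define $\Lambda\ge0$ by
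\[
\Lambda^2=\max_{m\in\cQ}\,\max_b\sum_{q\in\cQ_m}\|F^{m,b}_q\|_2^2 .
\]

\begin{lemma}\label{lem:moments}
Fix an even integer $r\ge2$. If $m\in\cQ$, $b\in\Z$ and $\cQ'\subseteq\cQ_m$, then
\[
\Bigl\|\sum_{q\in\cQ'}F_q^{m,b}\Bigr\|_r\ll M^\eps\Lambda.
\]
\end{lemma}
\begin{proof}
Put $G=F^{m,b}$ and expand the $r$th power of the norm. A tuple $(q_1,\ldots,q_r)$ contributes only if some sum of reduced fractions with these denominators is an integer. In that case each $q_i$ divides the least common multiple of the others, so
\[
q_i=\operatorname{lcm}_{j\ne i}d_{ij},\qquad d_{ij}=(q_i,q_j).
\]
Now sum $\prod_i|G_{q_i}(n)|$ over the variables $d_{ij}$ with $i<j$. Each variable occurs in exactly two factors. Applying Cauchy--Schwarz in each variable in turn bounds the sum by $\bigl(\sum_{q\in\cQ'}\tau(q)^{r}|G_q(n)|^2\bigr)^{r/2}$. It therefore suffices to prove, for each fixed $j$, that
\begin{equation}\label{eq:square}
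\E_n\Bigl(\sum_{q\in\cQ'}|G_q(n)|^2\Bigr)^j\ll M^\eps\Lambda^{2j}.
\end{equation}

Expand \eqref{eq:square} and fix $q_1,\ldots,q_{j-1}$, with product $t$. Write $q_j=uv$, where every prime factor of $u$ divides $t$ and $(v,t)=1$. There are $O(M^\eps)$ possible $u\le Q$. Since $c_{uv}=c_uc_v$,
\[
G_{uv}(n)=\sum_{u'\mid u}\mu(u/u')\,(G^{u',n})_v(n).
\]
Condition on the class of $n$ modulo $tu$. This fixes the first $j-1$ factors and the functions $G^{u',n}$, while $n$ remains uniform modulo $v$. Each $G^{u',n}$ has the form $F^{mu',b'}$ with $mu'\in\cQ$, and $v\in\cQ_{mu'}$. So the conditional mean of $\sum_v|G_{uv}(n)|^2$ is at most $\tau(u)^2\Lambda^2$. Induction on $j$ proves \eqref{eq:square}.
\end{proof}

\begin{lemma}\label{lem:Lambda}
Fix an even integer $s\ge2$, and suppose that $Q^s\le M$. For $m\in\cQ$, put $Q_m=\min(Q/m,(Y/D(m))^3)$. Then, for every $b$,
\begin{equation}\label{eq:self}
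\sum_{q\in\cQ_m}\|F_q^{m,b}\|_2^2\ll M^\eps D(m)^{3\sigma}Q_m^\sigma Q^{2\sigma/s}\Lambda.
\end{equation}
Consequently $\Lambda\ll M^\eps Y^{3\sigma}Q^{2\sigma/s}$.
\end{lemma}
\begin{proof}
Let $g=\sum_{q\in\cQ_m}F_q^{m,b}$. Every $q\in\cQ_m$ is at most $Q_m$. Fix an even $r_0\ge\max(s,1/\eps)$, and let $r\le r_0$ be the largest even integer with $mQ_m^r\le M$. Then $r\ge s$.

The frequencies of $t\mapsto g(b+mt)^{r/2}$ are $Q_m^{-r}$-separated. Its mean square is $\|g\|_r^r$, because $m$ is coprime to the period of $g$. The classical large sieve thus gives
\[
\frac mM\sum_{x\equiv b\,(m)}|g(x)|^r\ll\|g\|_r^r.
\]
The left side of \eqref{eq:self} equals $(m/M)\sum_{x\equiv b\,(m)}F(x)\overline{g(x)}$. By H\"older's inequality, \eqref{eq:spread}, Lemma~\ref{lem:moments} and $D(m)^3\ge m$, this is
\[
\ll D(m)^{3\sigma(1-1/r)}M^{\sigma/r}\|g\|_r\ll M^\eps D(m)^{3\sigma}(M/m)^{\sigma/r}\Lambda.
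\]
If $r=r_0$, then $(M/m)^{\sigma/r}\le M^\eps$. Otherwise $M/m<Q_m^{r+2}$, so $(M/m)^{\sigma/r}\le Q_m^\sigma Q^{2\sigma/s}$. This proves \eqref{eq:self}. For the last assertion, choose $m$ and $b$ attaining $\Lambda$ and use $D(m)^3Q_m\le Y^3$.
\end{proof}

\subsection{Small sums of fractions with cube denominators.}
The next lemma lets us use a moment beyond the range of exact orthogonality. It says that when a sum of such fractions is tiny but nonzero, a quarter of the terms almost determine the rest.

\begin{lemma}\label{lem:near}
Fix a positive integer $j$, and put $r=4j$. Let $\alpha\ge0$ be supported on those rationals in $\R/\Z$ whose reduced denominators $q$ satisfy $Y\le D(q)<2Y$. Let $\Delta>0$ and $K=\Delta(2Y)^{3r}$. Then
\[
\sum_{0<\|\xi_1+\cdots+\xi_r\|\le\Delta}\alpha(\xi_1)\cdots\alpha(\xi_r)\ll Y^\eps K^3\Bigl(\sum_\xi\alpha(\xi)^4\Bigr)^{j}.
\]
\end{lemma}
\begin{proof}
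Divide the indices into four groups of size $j$. By the arithmetic--geometric mean inequality and symmetry, we may replace the summand by $\alpha(\xi_1)^4\cdots\alpha(\xi_j)^4$, keeping all $\xi_i$ in the support of $\alpha$. It remains to show that given $\xi_1,\ldots,\xi_j$ have $O(Y^\eps K^3)$ completions.

Let $d_i\in[Y,2Y)$ be the value of $D$ at the denominator of $\xi_i$. Put $m=d_1\cdots d_j$ and $t=d_{j+1}\cdots d_r$, so that $t\le8^jm^3$. Modulo one, write
\[
\xi_1+\cdots+\xi_j=\frac u{m^3},\qquad \xi_1+\cdots+\xi_r=\frac v{(mt)^3},\quad 0<|v|\le K.
\]
Here $m$ and $u$ are given, and there are at most $2K$ choices of $v$. Clearing denominators gives
\[
ut^3\equiv v\pmod{m^3}.
\]
Modulo a prime power $p^i\parallel m^3$, this congruence has at most $3(v,p^i)$ solutions $t$. That is trivial if $p^i\mid v$. Otherwise the valuation of $t$ is determined, and the cube of its unit part is determined modulo $p^i/(v,p^i)$. So there are $O(Y^\eps K)$ choices of $t$, and then $O(Y^\eps)$ choices of $d_{j+1},\ldots,d_r$.

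Let $t'=\operatorname{lcm}(d_{j+1},\ldots,d_r)$. The addition map from $\prod_{i>j}(d_i^{-3}\Z/\Z)$ onto $(t')^{-3}\Z/\Z$ has fibres of size $(t/t')^3$. If a completion exists, then $v/(mt)^3\in(mt')^{-3}\Z$, so $(t/t')^3$ divides $v$. Hence there are at most $K$ choices of $\xi_{j+1},\ldots,\xi_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
For (i), use Lemma~\ref{lem:Lambda} with $s=4$ and $m=1$. The sum is $\ll M^\eps Q^{3\sigma/2}\Lambda\ll M^{2\eps}Q^{2\sigma}Y^{3\sigma}$.

For (ii), write $Y_0=D(q_0)$. Parseval's identity modulo $q$ and \eqref{eq:spread} give $E(q)\le2D(q)^{3\sigma}$ for $q\le M^{1/4}$. The sum in (ii) has at most $8Y^3$ terms, so we may assume that $Y>M^\eps$.

Use the family $\cQ$ with parameters $(2Y_0Y)^3$ and $2Y_0Y$ in place of $Q$ and $Y$. Since $3\sigma=0.2503$, Lemma~\ref{lem:Lambda} with $s=1000$ gives
\begin{equation}\label{eq:Lambda}
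\Lambda\ll M^\eps(Y_0Y)^{0.251}.
\end{equation}
Since $Y^{12}\le M^{0.0024}$, there is a multiple $r$ of $4$ with
\[
M^{1.01}\le Y^{3r}\le M^{1.0125}.
\]
It is bounded in terms of $\eps$. Let $g_b=\sum_qF_q^{q_0,b}$, where $q$ runs over the range in (ii). Parseval's identity modulo $q_0$, followed by H\"older's inequality, gives
\begin{equation}\label{eq:holder}
\begin{split}
\sum_qE(q_0q)\le\E_{b\bmod q_0}\|g_b\|_2^2
&=\frac1M\sum_{b\bmod q_0}\ \sum_{x\equiv b\,(q_0)}F(x)\overline{g_b(x)}\\
&\le M^{\sigma/r}\max_b\Bigl(\frac{q_0}M\sum_{x\equiv b\,(q_0)}|g_b(x)|^r\Bigr)^{1/r}.
\end{split}
\end{equation}

Fix $1\le b\le q_0$. Write $g_b(b+q_0t)=\sum_\xi a_\xi\e(\xi t)$, and put $\alpha(\xi)=|a_\xi|+|a_{-\xi}|$. This function has the support required in Lemma~\ref{lem:near}. Moreover $\alpha\le4Y_0^{3\sigma}$ by \eqref{eq:spread}, and $\sum_\xi\alpha(\xi)^2\le4\Lambda^2$.

Majorize the range of $t$ by $\psi(q_0t/M)$, where $\psi\ge\1_{[-1,1]}$ is a fixed Schwartz function whose Fourier transform is supported in $[-1,1]$. Expand $|g_b|^r$ and apply Poisson summation. The tuples of frequencies with sum zero contribute $O(\|g_b\|_r^r)$. Any other tuple contributes only if its sum is within $\Delta=q_0/M$ of zero. Since $q_0\le Y_0^3\le M^{0.0006}$, Lemma~\ref{lem:near} applies with $K\ll M^{0.0131}$. Thus
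\[
\frac{q_0}M\sum_{x\equiv b\,(q_0)}|g_b(x)|^r\ll\|g_b\|_r^r+M^{0.04}\bigl(Y_0^{6\sigma}\Lambda^2\bigr)^{r/4}.
\]
We have $M^{0.04}\le Y^{0.12r}$. By Lemma~\ref{lem:moments} and \eqref{eq:Lambda}, the $r$th root of the right side is $\ll M^{2\eps}(Y_0Y)^{0.251}$. Finally, $M^{\sigma/r}\le Y^{3\sigma/1.01}\le Y^{0.248}$. Substituting in \eqref{eq:holder} proves (ii).
\end{proof}

\section{Large values on the minor arcs}

\begin{proposition}\label{prop:minor}
Fix an integer $k\ge1000$, and put $\kappa=1/(400k^2)$. The set
\[
\cE=\{\theta\in\fm:S^*(\theta)\ge X^{3/4-\kappa}\}
\]
has measure $|\cE|\ll X^{-3+78/k}$.
\end{proposition}

We assume throughout that $X$ is large in terms of $k$, and we set
\[
P=X^{1/k},\qquad U=P^{1/k},\qquad L=U^{1/200}=X^{2\kappa},\qquad \eta=U^{-6}.
\]
By the prime number theorem in progressions and the pigeonhole principle, there are $U'\in[U,2U]$, $P'\in[P,2P]$ and sets of primes congruent to $1$ modulo $4$,
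\[
\cL\subseteq[U',(1+L^{-6})U'],\qquad \cP\subseteq[P',(1+L^{-6})P'],
\]
with $|\cL|\ge U/L^7$ and $|\cP|\ge P/L^7$. Put
\[
W=\lceil LX/(U'P')\rceil,\qquad y=1/(U'P'X^2).
\]
Then $X/P^2\le W\le X$.

\subsection{Preliminaries on the upper half-plane.}
Distances on the upper half-plane $\HH$ are hyperbolic. Let
\[
\hgt(z)=\max_{\gamma\in\mathrm{SL}_2(\Z)}\Im\gamma z,\qquad
\Theta(z)=(\Im z)^{1/4}\sum_{m\in\Z}\e(m^2z).
\]
The function $\log\hgt$ is $1$-Lipschitz. We use three known results.

\smallskip\noindent
\emph{(a) The theta function} \cite{Shimura}. We have $\Theta(z)\ll\hgt(z)^{1/4}$. If $\ell\equiv1\pmod4$ is prime and $\gamma\in\Gamma_0(4\ell)$ has lower right entry $d$, then
\[
\Theta(\ell\,\gamma z)=\Bigl(\frac d\ell\Bigr)\omega(\gamma,z)\,\Theta(\ell z),
\]
where $\omega(\gamma,z)$ has modulus one and does not depend on $\ell$.

\smallskip\noindent
\emph{(b) Hecke operators} \cite{KS}. For a prime $p\nmid B$, let $\mathcal T_p\Phi(z)$ be the average of $\Phi(p\,\gamma z)$ over the $p+1$ cosets $\gamma\in(\Gamma_1(B)\cap\Gamma_0(p))\backslash\Gamma_1(B)$. On the functions of mean zero in $L^2(\Gamma_1(B)\backslash\HH)$, the operator $\mathcal T_p$ has norm at most $2p^{-1/4}$.

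\smallskip\noindent
\emph{(c) The large sieve for rationals} \cite[Corollary 1.4]{Young}. In dual form, this states that for any complex numbers $\beta_\chi$ indexed by primitive Dirichlet characters,
\[
\sum_{\substack{0<|c|,|d|\le Z\\(c,d)=1}}\Bigl|\sum_{m\le Q}\ \sideset{}{^*}\sum_{\chi\bmod m}\beta_\chi\,\chi(d)\overline{\chi(c)}\Bigr|^2\ll(Q^2+Z^2)^{1+\eps}\sum_\chi|\beta_\chi|^2.
\]

We also need to know that few of our points lie high in the cusp.

\begin{lemma}\label{lem:height}
Let $\theta\in\fm$, let $1\le t\le X^{0.01}$ be an integer, and let $X^{-2.01}\le v\le X^{-2}$. Put $H_w=\hgt(6t\theta w+iv)$. Then for $H\ge1$,
\[
\sum_{1\le w\le W,\ H_w\ge H}H_w^{1/4}\ll X^\eps(WH^{-3/4}+X^{0.7}).
\]
\end{lemma}
\begin{proof}
If $H_w\ge H$, there is an integer $1\le c\le(Hv)^{-1/2}$ with $\|6t\theta wc\|\le(v/H)^{1/2}$. In particular $H\le X^{2.01}$. By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\le X^{5/3}$ and $|6t\theta q-a|\le X^{-5/3}$. Since $\theta\in\fm$, we have $6tq>X^{4/3}$.

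The number of $1\le n\le Z$ with $\|6t\theta n\|\le\Delta$ is $O((Z/q+1)(q\Delta+1))$. Taking $n=wc$ and using the divisor bound, we find that
\[
\#\{w\le W:H_w\ge H\}\ll X^\eps\bigl(W/H+X^{0.7}H^{-1/2}+1\bigr)\ll X^\eps\bigl(W/H+X^{0.7}H^{-1/3}\bigr).
\]
A dyadic summation completes the proof.
\end{proof}

Let $\phi$ be continuous, equal to $1$ on $[0,1]$, linear on $[1,2]$, and zero beyond $2$. Put
\[
V(z)=\Theta(z)\,\phi(\hgt(z)/L^8).
\]
By (a) and Cauchy's estimate, the hyperbolic gradient of $\Theta$ is $O(\hgt(z)^{1/4})$. So the supremum and the Lipschitz constant of $V$ are both $O(L^2)$.

Let $\mathcal F$ be the family of functions
\[
\Phi(z)=\frac1U\prod_{i=1}^5V(\ell_iz)\prod_{i=6}^{10}\overline{V(\ell_iz)},
\]
where $\ell_1,\ldots,\ell_{10}\in\cL$ and $\ell_1\cdots\ell_{10}$ is not a square. Each $\Phi\in\mathcal F$ is $1$-Lipschitz and bounded by $1$. Put $B=4\ell_1\cdots\ell_{10}\ll U^{10}$. By (a), $\Phi$ transforms under $\Gamma_0(B)$ by the nonprincipal character $\prod_i(\frac{\cdot}{\ell_i})$. It is therefore a function of mean zero on $\Gamma_1(B)\backslash\HH$.

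Finally, let $\mathcal Z\subseteq\R/\Z$ be the set of $x$ such that
\[
\hgt(x+iy)\le U^{10}\qquad\text{and}\qquad
\max_{\Phi\in\mathcal F}\bigl|\E_{p\in\cP}\Phi(p(x+iy))\bigr|\ge\eta.
\]
This set does not depend on $\theta$.

\subsection{Differencing along multiples of two primes.}

\begin{lemma}\label{lem:visits}
If $\theta\in\cE$, then $6\theta w\in\mathcal Z$ for at least $\eta W$ integers $w\in[W]$.
\end{lemma}
\begin{proof}
For $Y\le X$, the sequence $\1_{[1,Y]}(n)\exp(\pi n^2/X^2)$ has bounded variation, so its Fourier series has $L^1$ norm $O(\log X)$. Hence there is a real $\xi$ for which
\[
G(n)=\exp(-\pi n^2/X^2)\,\e(\theta n^3+\xi n)
\]
satisfies $|\sum_{n\in\Z}G(n)|\ge X^{3/4}/L$. Put
\[
C(u)=\sum_{m\in\Z}G(m+u)\overline{G(m-u)}
=X^{1/2}\exp(-2\pi u^2/X^2)\,\e(2\theta u^3+2\xi u)\,\Theta(6\theta u+iX^{-2}).
\]
Let $t=\ell p$ with $\ell\in\cL$ and $p\in\cP$. Cauchy--Schwarz over the residue classes modulo $2t$ gives
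\[
X^{3/2}L^{-2}\le2t\sum_{w\in\Z}C(tw).
\]
The term $w=0$ is $O(X)$, the terms with $|w|>W$ are negligible, and $C(-u)=\overline{C(u)}$. Therefore
\begin{equation}\label{eq:diff}
\Re\,\E_{w\in[W]}X^{-1/2}C(tw)\gg L^{-3}.
\end{equation}

We make three changes in \eqref{eq:diff}. By Lemma~\ref{lem:height}, replacing $\Theta$ by $V$ costs $O(X^\eps L^{-6})$. Next, put $z_w=6\theta w+iy$. The point $6\theta tw+iX^{-2}$ is within $O(L^{-6})$ of $tz_w$, so replacing it by $tz_w$ costs $O(L^{-4})$. Replacing $t$ by $U'P'$ in the Gaussian factor also costs $O(L^{-4})$. Averaging over $\ell$ and $p$, we obtain
\begin{equation}\label{eq:sup}
\E_{w\in[W]}\,\E_{p\in\cP}\sup_{\beta\in\R^2}|\Psi(pz_w,\beta)|\gg L^{-3},
\qquad \Psi(z,\beta)=\E_{\ell\in\cL}\,\e(\beta_1\ell+\beta_2\ell^3)V(\ell z).
\end{equation}

As a trigonometric polynomial in $\beta$, the function $\Psi^5$ has $O(U^4)$ frequencies. Hence
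\[
\sup_\beta|\Psi(z,\beta)|^{10}\ll U^4\int_{[0,1]^2}|\Psi(z,\beta)|^{10}\,d\beta.
\]
Apply H\"older's inequality to \eqref{eq:sup} and expand this integral. This gives
\[
L^{-30}\ll U^4\,\E_{\ell_1,\ldots,\ell_{10}\in\cL}\Bigl|\E_{w,p}\prod_{i\le5}V(\ell_ipz_w)\prod_{i>5}\overline{V(\ell_ipz_w)}\Bigr|.
\]
There are $O(|\cL|^5)$ tuples with square product, and they contribute $O(U^4|\cL|^{-5}L^{20})=O(L^{-145})$. So some $\Phi\in\mathcal F$ has $|\E_{w,p}\Phi(pz_w)|\gg L^{-30}U^{-5}$, and this exceeds $3\eta$.

It follows that $|\E_p\Phi(pz_w)|\ge\eta$ for at least $2\eta W$ values of $w$. By Lemma~\ref{lem:height}, at most $\eta W$ of them have $\hgt(z_w)>U^{10}$.
\end{proof}

\subsection{The large sieve on the horocycle.}
Partition $\R/\Z$ into $\lceil X^2\rceil$ equal arcs, which we call cells.

\begin{lemma}\label{lem:cells}
The set $\mathcal Z$ meets at most $XP^{16}$ cells.
\end{lemma}
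\begin{proof}
We first show that
\begin{equation}\label{eq:hecke}
|\mathcal T_p\Phi(z)|\le\eta/10\qquad(\Phi\in\mathcal F,\ p\in\cP,\ \hgt(z)\le U^{10}).
\end{equation}
The function $\mathcal T_p\Phi$ is $1$-Lipschitz. If its modulus at $z$ is $v\le1$, then its modulus is at least $v/2$ on the ball of radius $v/2$ about $z$. This ball contains $O(U^{10})$ points of any $\mathrm{SL}_2(\Z)$-orbit, and $\Gamma_1(B)\backslash\HH$ has area $O(U^{20})$. By (b), $v^4\ll U^{30}P^{-1/2}$. Since $P\ge U^{1000}$, this proves \eqref{eq:hecke}.

Choose an $(\eta/2)$-net of $O(U^{13})$ points in the part of the standard fundamental domain where $\Im z\le U^{10}$. Let $x\in\mathcal Z$. Write $x+iy=\gamma z'$, with $z'$ in this region and with $\gamma\in\mathrm{SL}_2(\Z)$ having bottom row $(c,d)$. Since $|cz'+d|^2\le U^{10}/y$, we have $|c|,|d|\le XP$. If $z_0$ is the net point nearest to $z'$, then
\begin{equation}\label{eq:large}
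|\E_{p\in\cP}\Phi(p\,\gamma z_0)|\ge\eta/2
\end{equation}
for some $\Phi\in\mathcal F$. The data $z_0,c,d$ confine $x$ to an arc of length $O(y)$, which meets at most two cells. There are $O(U^{53})$ choices for $\Phi$, $z_0$ and the class of $\gamma$ modulo $B$. We fix them, and show that there are $O(X^{1+\eps}P^{15})$ possible rows $(c,d)$. This will prove the lemma. We may discard the $O(1)$ rows with $cd=0$.

The function $z\mapsto\Phi(pz)$ is invariant under $\Gamma_1(B)\cap\Gamma_0(p)$. Hence, for $\gamma$ in the fixed class,
\[
\Phi(p\,\gamma z_0)=g_p(c:d)
\]
for a function $g_p$ on $\mathbb P^1(\mathbb F_p)$ with $|g_p|\le1$. The coset representatives in (b) may be chosen in $\Gamma(B)$. So the mean of $g_p$ is $\mathcal T_p\Phi(\gamma z_0)$, which is at most $\eta/10$ in modulus by \eqref{eq:hecke}.

Expand $g_p$ in multiplicative characters on the $p-1$ points with $p\nmid cd$, and omit the principal character. This gives
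\[
x_p=x_p(c,d)=\sum_{\substack{\chi\bmod p\\\chi\ne\chi_0}}a_\chi\,\chi(d)\overline{\chi(c)},\qquad \sum_\chi|a_\chi|^2\le1,\qquad |x_p|\le2.
\]
The omitted coefficient is at most $\eta/8$ in modulus, and only $O(k)$ primes of $\cP$ divide $cd$. Thus \eqref{eq:large} implies that $|\sum_px_p|\ge\eta|\cP|/4$.

Let $\Sigma(c,d)$ be the $k$th elementary symmetric function of the $x_p$. For $i\ge2$ we have $|\sum_px_p^i|\le(2|\cP|^{1/2})^i$, and $|\cP|^{1/2}=o(\eta|\cP|)$. Newton's identities therefore give $|\Sigma(c,d)|\gg(\eta|\cP|)^k$ for each row that we are counting.

On the other hand, $\Sigma$ is a combination of primitive characters of modulus $O(P^k)=O(X)$, with coefficients satisfying $\sum|\beta_\chi|^2\le|\cP|^k$. By (c), the number of rows is
\[
\ll X^{2+\eps}P^2(\eta^2|\cP|)^{-k}\le X^{1+\eps}P^2U^{13k}=X^{1+\eps}P^{15}.\qedhere
\]
\end{proof}

\subsection{Overlapping progressions.}

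\begin{proof}[Proof of Proposition~\ref{prop:minor}]
For $\theta,\theta'\in\cE$, let $\nu(\theta,\theta')$ count the pairs $(w,w')\in[W]^2$ with $\|6\theta w-6\theta'w'\|\le X^{-2}$. Since $\theta'\in\fm$, each $w$ has at most one partner $w'$, so $\nu\le W$. Put $K=P^{19}$. Lemmas~\ref{lem:visits} and~\ref{lem:cells}, with Cauchy--Schwarz over the cells that meet $\mathcal Z$, give
\[
\int_\cE\int_\cE\nu(\theta,\theta')\,d\theta\,d\theta'\ge\frac{(\eta W|\cE|)^2}{XP^{16}}\ge\frac{2W}K|\cE|^2.
\]
Hence $\nu\ge W/K$ on a set of pairs of measure at least $|\cE|^2/K$.

Fix such a pair, with real representatives. Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima, with respect to $\Z^3$, of the body
\[
\{(s,t,n)\in\R^3:\ |s|,|t|\le W,\ |6\theta s-6\theta't-n|\le X^{-2}\}.
\]
It contains at least $W/K$ integer points, and at most $O(\prod_i\max(1,\lambda_i^{-1}))$. Its volume is at most $8$, so $\lambda_1\lambda_2\lambda_3\gg1$ by Minkowski's second theorem. It follows that $\lambda_3>1$ and $\lambda_1\min(1,\lambda_2)\ll K/W$.

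Suppose that $\lambda_2\le1$. Take independent integer vectors $(s_i,t_i,n_i)$ attaining $\lambda_1$ and $\lambda_2$, and put $q=s_1t_2-s_2t_1$. Then $q\ll KW$, and
\[
6\theta q-(n_1t_2-n_2t_1)\ll KX^{-2},\qquad 6\theta'q-(n_1s_2-n_2s_1)\ll KX^{-2}.
\]
If $q=0$, all three $2\times2$ minors vanish, contrary to independence. If $q\ne0$, the first estimate contradicts $\theta\in\fm$. So $\lambda_2>1$ and $\lambda_1\ll K/W$.

Thus there are integers $s,t\ll K$, not both zero, with $\|6\theta s-6\theta't\|\ll KP^2X^{-3}$. We have $t\ne0$ because $\theta\in\fm$. For fixed $\theta$, this confines $\theta'$ to a set of measure $O(K^3P^2X^{-3})$. Therefore $|\cE|\ll K^4P^2X^{-3}=P^{78}X^{-3}$.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\sigma_0=1/12+\delta$, and suppose that $D_3(N)/N^{1-\sigma_0}$ is unbounded. Then there are arbitrarily large $N$ such that
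\begin{equation}\label{eq:record}
D_3(N')\le D_3(N)(N'/N)^{1-\sigma_0}\qquad(1\le N'\le N).
\end{equation}
Take such an $N$ and an extremal set $A\subseteq[N]$. Put
\[
f=\frac N{|A|}\1_A,\qquad \widehat f(\theta)=\frac1N\sum_xf(x)\e(-\theta x),\qquad X=N^{1/3},\qquad R=N^\delta.
\]
The case $N'=1$ of \eqref{eq:record} gives $f\le N^{\sigma_0}$. Thus
\begin{equation}\label{eq:parseval}
|\widehat f|\le1,\qquad N\int_0^1|\widehat f(\theta)|^2\,d\theta\le N^{\sigma_0}.
\end{equation}
If $d^3\le N$, the part of $A$ in a residue class modulo $d^3$ rescales to a set with no cube differences in an interval of $\lceil N/d^3\rceil$ integers. By \eqref{eq:record}, it has at most $2|A|d^{3\sigma_0-3}$ elements. Splitting a class modulo $q$ into classes modulo $D(q)^3$, we get
\begin{equation}\label{eq:classes}
\frac qN\sum_{x\equiv b\,(q)}f(x)\le2D(q)^{3\sigma_0}\qquad(q\le N^{1/3}).
\end{equation}

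Since no two elements of $A$ differ by a positive cube,
\begin{equation}\label{eq:zero}
N\int_0^1|\widehat f(\theta)|^2\,\Re T(\theta)\,d\theta=0.
\end{equation}
We show that the left side is positive when $N$ is large.

\smallskip\noindent
\emph{The minor arcs.} Use Proposition~\ref{prop:minor} with $k=1000$, so that $\kappa=25\delta$. By Lemma~\ref{lem:arcs} and \eqref{eq:parseval}, the contribution of $\fm\setminus\cE$ is
\[
\ll N^{\sigma_0}R^2X^{-1/4-\kappa}=N^{3\delta-25\delta/3}=o(1).
\]
By \eqref{eq:weyl} and $|\widehat f|\le1$, the contribution of $\cE$ is
\[
\ll N|\cE|R^2X^{-1/4+\eps}\ll R^2X^{0.078-1/4+\eps}=o(1).
\]

\smallskip\noindent
\emph{The major arcs.} The error term in Lemma~\ref{lem:arcs} contributes $O(N^{\sigma_0}R^3X^{-1/3+\eps})=o(1)$. Put $M=\lceil N^{1+1/20000}\rceil$. By Lemma~\ref{lem:factor}, \eqref{eq:rho} and \eqref{eq:parseval}, the main terms with $q>M^{1/4}$ contribute
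\[
\ll N^{\sigma_0+\eps}R^2M^{-1/12}=o(1).
\]
The main terms with $D(q)\le R$ are nonnegative. The one with $q=1$ is $\gg1$, because $|\widehat f(\beta)|\ge1/2$ for $|\beta|\le1/(6N)$. Since $J\ge0$ and $\int_\R J=1$, the remaining main terms are bounded in absolute value by
\begin{equation}\label{eq:rest}
\sup_\beta\sum_{\substack{q\le M^{1/4}\\D(q)>R}}\ \sum_{\substack{a\bmod q\\(a,q)=1}}|S_R(a,q)|\,|\widehat f(a/q+\beta)|^2.
\end{equation}

Fix $\beta$, and define $F(x)=(M/N)f(x)\e(-\beta x)$ on $[M]$, with $f=0$ outside $[N]$. Then $\widehat F(\xi)=\widehat f(\xi+\beta)$. By \eqref{eq:classes} and $f\le N^{\sigma_0}$, the function $F$ satisfies \eqref{eq:spread}, so Proposition~\ref{prop:energy} applies.

First consider the $q$ with $R<D(q)\le M^{1/5000}$. Write $q=q_0q_1$ as in Lemma~\ref{lem:factor}. Split the sum according to the value of $q_0$ and the dyadic range $Y\le D(q_1)<2Y$. There are $(\log N)^{O(1)}$ pieces, and in each of them $D(q_0)Y>R/2$. By Lemma~\ref{lem:factor} and Proposition~\ref{prop:energy}(ii), each piece is
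\[
\ll N^\eps D(q_0)^{0.251-1/3}\,Y^{0.499-0.4995}\ll N^\eps R^{-0.0005}.
\]

Next consider the $q$ with $D(q)>M^{1/5000}$. Split them into dyadic ranges $q\asymp Q$ and $D(q)\asymp Y$. Since $q\ge D(q)$, we have $Q^2Y^3\gg M^{1/1000}$. By Lemma~\ref{lem:factor}, \eqref{eq:rho} and Proposition~\ref{prop:energy}(i), each piece is
\[
\ll N^\eps R^2(Q^2Y^3)^{\sigma-1/10}\ll N^{-1/100000}.
\]
Taking $\eps$ sufficiently small, we conclude that \eqref{eq:rest} is $o(1)$. The left side of \eqref{eq:zero} is therefore $\gg1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bohr}]
Let $N=\lfloor X^3\rfloor$. By averaging, some translate of the box $\prod_i[0,\eta_i)$ in $(\R/\Z)^d$ contains $(\alpha_1x,\ldots,\alpha_dx)$ for at least $N\eta_1\cdots\eta_d$ integers $x\in[N]$. If $C$ is large enough, this number exceeds $D_3(N)$ by Theorem~\ref{thm:main}. So two of these integers differ by $n^3$ for some $1\le n\le X$, and then $\|\alpha_in^3\|<\eta_i$ for every $i$.
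\end{proof}

\end{document}
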